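\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{stmaryrd}
\usepackage{hyperref}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}[1]{\K\{\!\{#1\}\!\}}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}
\newcommand{\ub}{\mathbf u}
\newcommand{\vb}{\mathbf v}
\newcommand{\tb}{\mathbf t}
\newcommand{\cb}{\mathbf c}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\wdh}{\widehat}
\newcommand{\wdt}{\widetilde}
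\newcommand{\lgw}{\longrightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Gr}{\operatorname{r}}
\newcommand{\Fr}{\operatorname{r}^{\mathcal F}}
\newcommand{\Wr}{\operatorname{r}^{\mathcal W}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\het}{\operatorname{ht}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{An algebraization Theorem for morphisms of analytic local rings}
\author{Claude}
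\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a morphism of analytic local rings is algebraizable over its base (over $\C$, is the germ of a projective morphism) as soon as its completion is. This extends Gabrielov's rank Theorem from the image of a map to the map itself, with no hypothesis on singularities or nilpotent elements. As a Corollary, an analytic map germ which is formally equivalent to a polynomial one is analytically equivalent to it. The proof gives a rank criterion for algebraizability, which shows that every germ of a proper holomorphic map is the germ of a projective morphism.
\end{abstract}

\maketitle

\section{Introduction}

Germs of algebraic maps behave well under completion. The formal relations between their components are generated by algebraic ones, and two such germs which are formally equivalent are equivalent. Both statements fail for analytic germs \cite{Ga1,Sh}. Gabrielov's rank Theorem \cite{Ga2,BCR1} singles out one feature of algebraic maps, namely that the image lies in a variety of the expected dimension, and shows that this feature can be tested formally. Belotto da Silva, Curmi and Rond \cite{BCR2} extended it to other families of rings of power series. We prove that \emph{being algebraic} can itself be tested formally, see Theorem \ref{thm:main}.

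For maps with isolated singularities this is no surprise, since they are always algebraizable. In general there are two classical obstructions: the transcendental image found by Osgood \cite{Os}, and the transcendental variation of moduli found by Whitney \cite{Wh}. We show that, once they are measured on the right subvarieties and to the right order, these are the only obstructions, see Theorem \ref{thm:criterion}.

\bigskip

Let $\K$ be a field of characteristic zero and let $(\W{x_1,\ldots,x_n})_n$ be a Weierstrass family over $\K$, see Definition \ref{def:W}. The main examples are convergent and formal power series. A \emph{W-algebra} is a nonzero quotient $A=\W{\y}/I$, and we set $A\{\!\{\z\}\!\}=\W{\y,\z}/I\,\W{\y,\z}$. We say that a morphism of W-algebras $\phi:A\lgw B$ is \emph{algebraizable} if there is an isomorphism of $A$-algebras
\[
B\simeq A\{\!\{\z\}\!\}/(g_1,\ldots,g_s)\qquad\text{with } g_1,\ldots,g_s\in A[\z].
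\]
For complex analytic algebras, this means that the associated map germ is isomorphic, over its target, to the germ of a projective morphism at one point of the source. For the completion $\wdh\phi$, taken in the family of formal power series, it means that $\wdh B$ is the completion at a $\K$-point of a finitely generated $\wdh A$-algebra.

The rank Theorem holds under the following assumption \cite[Theorem 1.1 and Corollary 1.2]{BCR2}:
\begin{enumerate}
\item[(G)] the family consists of the convergent power series over a complete valued field, or it is W-temperate in the sense of \cite[Definition 2.2]{BCR2}.
\end{enumerate}

\begin{theorem}[Algebraization Theorem]\label{thm:main}
Assume \textup{(G)}, and let $\phi:A\lgw B$ be a morphism of W-algebras. Then
\[
\wdh\phi\ \text{ is algebraizable}\ \Longrightarrow\ \phi\ \text{ is algebraizable}.
\]
\end{theorem}

The proof is given in $\S$\ref{sec:proof}. When $A=\K$, the statement follows at once from Artin's approximation Theorem \cite{Ar1}. In general, the coefficients of the $g_i$ may depend on the variables of $A$ only. This is a nested approximation problem for transcendental equations, and nested approximation is false for such equations \cite{Ga1}.

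We argue instead through a numerical criterion. Write $B=\W{\y,\x}/(f)$, where $\y$ are the variables of $A$. To a point of the source we attach its image, together with the $n$-jet of $f$ up to changes of the coordinates $\x$ and of the generators $f$. Along an associated prime $\p$ of the Tjurina module $T(f)$, this defines a \emph{jet morphism} $\theta_{\p,n}$, see Definition \ref{def:jet}. We denote by $\Gr$ the generic rank of a morphism, and by $\Wr$ and $\Fr$ the dimensions of its image and of the image of its completion.

\begin{theorem}[Rank criterion]\label{thm:criterion}
In any Weierstrass family of characteristic zero, $\phi$ is algebraizable if and only if
\[
\Gr(\theta_{\p,n})=\Wr(\theta_{\p,n})\qquad\text{for all }\p\in\Ass T(f)\text{ and all }n\geq1.
\]
It is enough to check this for one sufficiently large $n$.
\end{theorem}

The condition is void when $T(f)$ is finite over $A$. This is the setting of finite determinacy and of the algebraization results of Artin \cite[Theorem 3.8]{Ar2} and Elkik \cite{El}. For non-isolated singularities, algebraic models are known to exist up to homeomorphism, see \cite{BPR}. Our proof borrows three ideas. As in \cite{BPR}, we deform the given equations to algebraic ones inside a smooth family, which comes here from Popescu's Theorem \cite{Po}. As in the study of fields of definition \cite{Bu}, we control this deformation by the Kodaira--Spencer class of \emph{discontinuous} derivations. Finally, we trivialize it by the homotopy method of Mather \cite{Ma}. The main new point is that the vanishing of this class amounts to finitely many equalities of ranks, to which the rank Theorem applies.

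Our first application concerns left-right equivalence.

\begin{corollary}[Formal rigidity of algebraic maps]\label{cor:LR}
Assume \textup{(G)}. Let $\phi:A\lgw B$ and $\phi':A'\lgw B'$ be morphisms of W-algebras, where $\phi'$ is algebraizable. Let $a:\wdh{A'}\lgw\wdh A$ and $b:\wdh{B'}\lgw\wdh B$ be isomorphisms such that $b\circ\wdh{\phi'}=\wdh\phi\circ a$. For every $k\in\N$, there are isomorphisms $\alpha:A'\lgw A$ and $\beta:B'\lgw B$, which agree with $a$ and $b$ to order $k$, such that $\beta\circ\phi'=\phi\circ\alpha$.

In particular, an analytic germ $(\K^N,0)\lgw(\K^m,0)$ which is formally left-right equivalent to a polynomial or Nash germ is analytically left-right equivalent to it. When $\K=\R$, the same holds for $C^\infty$ equivalence in place of formal equivalence.
\end{corollary}

Shiota \cite[Theorem 4]{Sh} proved this when \emph{both} germs are Nash, and showed that it fails when neither is. Kerner \cite{Ke} treats Nash germs, finite germs and germs of weakly finite singularity type. In Corollary \ref{cor:LR} nothing is assumed on $\phi$.

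The second application concerns the compatibility of elimination with completion, a problem raised in \cite{CPR} and \cite[\S1.2.4]{BCR1}. We denote by $R\langle\x\rangle$ the Henselization of $R[\x]$ at the origin.

\begin{corollary}[Elimination]\label{cor:elim}
Assume \textup{(G)}.
\begin{enumerate}[label=\textup{\roman*)}]
\item If $\wdh\phi$ is algebraizable, then $\Ker(\wdh\phi)=\Ker(\phi)\wdh A$ and $\wdh\phi(\wdh A)\cap B=\phi(A)$.
\item Let $R=\W{\y}$ and let $I$ be an ideal of $\W{\y,\x}$. If $I\,\K\lb\y,\x\rb$ is generated by elements of $\wdh R\langle\x\rangle$, then $I$ is generated by elements of $R\langle\x\rangle$, and
\[
I\,\K\lb\y,\x\rb\cap\wdh R=(I\cap R)\wdh R.
\]
\end{enumerate}
\end{corollary}

When $B$ is an integral domain, i) is the strong injectivity of regular morphisms \cite{Ga2,EH,Iz}. In the presence of nilpotent elements, equality of the usual ranks is no longer sufficient, see $\S$\ref{sec:examples}.

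Theorem \ref{thm:criterion} also has global consequences. The first statement below is an analogue of Paw\l ucki's Theorem on non-regular points \cite{Pa}, on which it relies.

\begin{theorem}\label{thm:global}
Let $\Phi:X\lgw Y$ be a morphism of complex spaces, and let $\mathcal N\subset X$ be the set of points where the germ of $\Phi$ is not algebraizable.
\begin{enumerate}[label=\textup{\roman*)}]
\item The set $\mathcal N$ is closed analytic, and the fibres of $\Phi|_{\mathcal N}$ have no isolated points.
\item If $\Phi$ is proper, then $\mathcal N$ is empty.
\end{enumerate}
\end{theorem}

Thus Corollaries \ref{cor:LR} and \ref{cor:elim}\,i) apply to every germ of a proper holomorphic map. The two Corollaries and Theorem \ref{thm:global} are proved in $\S$\ref{sec:appl}.

\begin{remark}
Theorem \ref{thm:main} contains Gabrielov's rank Theorem, although it does not give a new proof of it. Indeed, let $R=\C\{\y\}$ and suppose that $f\in\C\{\y,x\}$ formally divides a nonzero element of $\wdh R[x]$. Prime elements of $\wdh R\langle x\rangle$ remain prime in its completion, so $f$ belongs to $\wdh R\langle x\rangle$ up to a formal unit. By Corollary \ref{cor:elim}\,ii), it belongs to $R\langle x\rangle$ up to a convergent unit. Hence it divides a nonzero element of $R[x]$ in $\C\{\y,x\}$. This is statement (III) of \cite[\S1.2.2]{BCR1}, which is shown there to be equivalent to the rank Theorem.
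\end{remark}

\section{Weierstrass algebras and jet morphisms}

\subsection{Weierstrass families}

\begin{definition}[{\cite{DL}}]\label{def:W}
A \emph{Weierstrass family} assigns to every tuple of indeterminates $\x$ a $\K$-algebra $\K[\x]\subset\W{\x}\subset\K\lb\x\rb$. These algebras are stable under permutation of the indeterminates and satisfy $\W{\x,\y}\cap\K\lb\x\rb=\W{\x}$. Their elements with nonzero constant term are units, and Weierstrass division holds within the family.
\end{definition}

Morphisms of W-algebras are local $\K$-algebra homomorphisms. They are given by substitution.

\begin{proposition}\label{prop:W}
A Weierstrass family of characteristic zero has the following properties.
\begin{enumerate}[label=\textup{\roman*)}]
\item\label{W:ring} The ring $\W{\x}$ is an excellent Henselian regular local ring with completion $\K\lb\x\rb$. The family is closed under composition, partial derivatives and implicit functions, and it satisfies Noether normalization.
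\item\label{W:artin} Let $G\in\W{\x,\vb}^p$. Every formal solution $\wdh\vb(\x)$ of $G=0$ with $\wdh\vb(0)=0$ agrees, to any given order, with a solution in $\W{\x}$. In particular, prime ideals of $\W{\x}$ generate prime ideals of $\K\lb\x\rb$.
\item\label{W:jac} Let $\p\subset\W{\x}$ be a prime ideal with residue field $L$, where $\x=(x_1,\ldots,x_n)$. The gradient induces an injective map $(\p/\p^2)\otimes L\lgw L^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For i) and ii), see \cite[Theorem 1.1 and Remark 1.3]{DL} and \cite[\S2.3]{BCR2}. Excellence follows from closure under derivatives, by \cite[Theorem 102]{Mat1}. For iii), we may assume that $\W{x_1,\ldots,x_d}\lgw\W{\x}/\p$ is finite and injective. The minimal polynomials of $x_{d+1},\ldots,x_n$ over $\W{x_1,\ldots,x_d}$ belong to $\p$. They are separable, so their gradients are independent modulo $\p$. Finally, $(\p/\p^2)\otimes L$ has dimension $\het(\p)=n-d$.
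\end{proof}

In \ref{W:artin}, unknowns which occur polynomially need not vanish at the origin, as a translation shows.

\begin{theorem}[{Popescu \cite{Po}}]\label{thm:popescu}
If $R\lgw P$ is a regular homomorphism of Noetherian rings, that is, a flat homomorphism with geometrically regular fibres, then $P$ is a filtered colimit of smooth $R$-algebras. In particular, over an excellent Henselian local ring, the solutions of a polynomial system are dense in its formal solutions.
\end{theorem}

From now on we set
\[
R=\W{\y},\quad P=\W{\y,\x},\quad \y=(y_1,\ldots,y_m),\quad\x=(x_1,\ldots,x_N),
\]
and we denote by $\m$ the maximal ideal of $P$. The composite $R\lgw R[\x]_{(\y,\x)}\lgw\wdh P$ is regular by excellence, and $P\lgw\wdh P$ is faithfully flat. Hence $R\lgw P$ is regular \cite[Theorem 32.1]{Mat2}. By Theorem \ref{thm:popescu}, the module
\[
\Omega=\Omega_{P/R}
\]
of \emph{all} K\"ahler differentials is therefore flat over $P$. It is not finitely generated in general.

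The ring $R\langle\x\rangle$ is excellent and stable under partial derivatives. It is a subring of $P$ with the same completion, so $P$ is faithfully flat over it. An \emph{\'etale system} is a vector $E\in R[\x,\tb]^e$, where $\tb=(t_1,\ldots,t_e)$, such that $E(0)=0$ and $\det\partial_\tb E(0)\neq0$. It has a unique solution $\tb(\y,\x)$ vanishing at the origin.

\begin{lemma}\label{lem:etale}
Any finitely many elements $v_1,\ldots,v_p$ of the maximal ideal of $R\langle\x\rangle$ are the first components of the solution of an \'etale system.
\end{lemma}

\begin{proof}
By definition of the Henselization, there is an \'etale system $E'(\x,\tb')$ on whose solution $v_i=Z_i/Q_i$, where $Z_i,Q_i\in R[\x,\tb']$ and $Q_i(0)\neq0$. Add the equations $Q_it_i-Z_i$.
\end{proof}

\subsection{Ranks of morphisms with values in a domain}

Let $C=\W{\ub}/\p$ be an integral domain and $L=\Frac(C)$. We call a derivation $\delta$ of $L$ \emph{analytic} if it satisfies the chain rule $\delta(G(\vb))=\sum_i\partial_iG(\vb)\,\delta v_i$ for all series $G$ of the family and all $v_i\in\m_C$. Equivalently, $\delta$ is induced by an operator $\sum a_i\partial_{u_i}$, with $a_i\in L$, which kills $\p$. By Proposition \ref{prop:W}\,\ref{W:jac}, analytic derivations form an $L$-vector space $\cA(C)$ of dimension $\dim(C)$. For a morphism $\theta:\W{\w}\lgw C$ we set
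\[
\begin{gathered}
\Gr(\theta)=\dim_L\{\delta(\theta(\w))\mid\delta\in\cA(C)\},\\
\Fr(\theta)=\dim\big(\K\lb\w\rb/\Ker(\wdh\theta)\big),\qquad
\Wr(\theta)=\dim\big(\W{\w}/\Ker(\theta)\big).
\end{gathered}
\]
The vectors $\delta(\theta(\w))$ are annihilated by the Jacobian matrix of $\Ker(\theta)$, so $\Gr(\theta)\leq\Wr(\theta)$. The generic rank is a difference of ranks of Jacobian matrices over $L$, so it does not change under completion. Hence $\Gr(\theta)\leq\Fr(\theta)$ as well.

The results of \cite{BCR2} recalled in the introduction state that, under (G), the following Lemma holds when $C$ is a ring of power series. The extension to singular $C$ is standard, cf. \cite{BCR1} for $\K=\C$.

\begin{lemma}\label{lem:rank}
Assume \textup{(G)}. If $\Gr(\theta)=\Fr(\theta)$, then $\Gr(\theta)=\Wr(\theta)$.
\end{lemma}

\begin{proof}
By resolution of singularities \cite{Hi}, there are a finitely generated subalgebra $C[\tb]\subset L$ and a maximal ideal over $\m_C$ at which it is regular, of dimension $d=\dim(C)$. Let $\K'$ be the residue field there, and let $\overline\tb$ be the residue of $\tb$. In the W-temperate case $\K$ is algebraically closed, so $\K'=\K$. In the convergent case $\K'$ is a complete valued field and $\K'\otimes_\K\K\{\ub\}=\K'\{\ub\}$. In both cases $C'=\K'\otimes_\K C$ is a W-algebra for a family satisfying (G).

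Write $\K'\otimes_\K C[\tb]=C'[\vb]/\mathfrak b$, where $\vb=\tb-\overline\tb$, and set $D=C'\{\!\{\vb\}\!\}/(\mathfrak b)$. The ring $D$ has the same completion as a regular local ring of dimension $d$ containing $C$. So $D$ is a ring of power series over $\K'$ in $d$ variables, and $C\lgw D$ is injective. An analytic derivation of $D$ which kills $C$ also kills $\tb$, hence is zero. Thus the restriction map $\cA(D)\lgw\cA(C)\otimes_L\Frac(D)$ is bijective.

Let $\theta':\K'\{\!\{\w\}\!\}\lgw D$ be induced by $\theta$. We have just seen that $\Gr(\theta')=\Gr(\theta)$. Moreover $\Fr(\theta')\leq\Fr(\theta)$, and $\Wr(\theta')=\Wr(\theta)$ because $\Ker(\theta')$ lies over $\Ker(\theta)$ in a finite extension. It remains to apply the rank Theorem to $\theta'$.
\end{proof}

\subsection{Presentations}

If $A$ is a quotient of $R$, then $A\lgw B$ is algebraizable if and only if $R\lgw B$ is, and likewise for the completions. We may therefore assume that $A=R$. A \emph{presentation} of $B$, of size $(N,s)$, is a vector $f\in P^s$ together with an $R$-isomorphism $P/(f)\simeq B$. The size can be increased by appending zeros to $f$, or by appending the same new indeterminates to $\x$ and to $f$.

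Let $J(f)\subset P^s$ be the submodule generated by the vectors $f_ie_j$ and $\partial_{x_l}f$, where $(e_j)$ is the canonical basis. The \emph{Tjurina module} of $f$ is
\[
T(f)=P^s/J(f).
\]
We say that $f$ and $f'$ are \emph{contact equivalent} if $f'=U\psi(f)$, where $U\in\mathrm{GL}_s(P)$ and $\psi$ is an $R$-automorphism of $P$. The chain rule then gives
\begin{equation}\label{eq:J}
J(f')=U\psi(J(f)),\qquad\Ass T(f')=\psi(\Ass T(f)).
\end{equation}

\begin{lemma}\label{lem:contact}
Two presentations of $B$ of the same size are contact equivalent, by an automorphism $\psi$ which induces the identity of $B$.
\end{lemma}

\begin{proof}
Let $\pi,\pi':P\lgw B$ be the two surjections, and choose $\psi_l\in\m$ with $\pi'(\psi_l)=\pi(x_l)$. The induced maps $\overline\pi,\overline\pi'$ from $V=\m/(\m^2+(\y))$ to $\m_B/(\m_B^2+(\y))$ are surjective, so $\overline\pi=\overline\pi'\lambda$ for some $\lambda\in\mathrm{GL}(V)$. Since $\Ker(\overline\pi')$ is the image of $\Ker(\pi')$, we can modify $\psi_l$ by an element of $\Ker(\pi')$ so that its class is $\lambda(x_l)$. Then $\psi:x_l\mapsto\psi_l$ is an automorphism and $\pi'\psi=\pi$. So $f'$ and $\psi(f)$ generate the same ideal $I$. The same argument, applied to the two surjections $P^s\lgw I$, provides $U$.
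\end{proof}

We call an integer $n\geq1$ \emph{admissible} for $f$ if the map
\begin{equation}\label{eq:adm}
T(f)\lgw\bigoplus_{\p\in\Ass T(f)}T(f)_\p/\p^{n+1}T(f)_\p
\end{equation}
is injective. Every large $n$ is admissible. Indeed, if $0=\bigcap Q_\p$ is a primary decomposition in $T(f)$, it suffices that $\p^{n+1}T(f)\subset Q_\p$ for every $\p$.

\subsection{Jet morphisms and their ranks}\label{ssec:jets}

Let $\eta=(\eta_1,\ldots,\eta_m)$ and $\xi=(\xi_1,\ldots,\xi_N)$ be new indeterminates and let $n\geq1$. For a $\K$-algebra $\Lambda$, we set $\Lambda_{[n]}=\Lambda[\eta,\xi]/(\eta,\xi)^{n+1}$. Consider the pairs $\gamma=(U,h)$, where $U$ is an $s\times s$ matrix over $\Lambda_{[n]}$ and $h$ is an $N$-tuple of elements of $(\eta,\xi)\Lambda_{[n]}$. They act $\Lambda$-linearly on $\Lambda_{[n]}^s$ by
\[
\gamma\cdot v=U\,v(\eta,h(\eta,\xi)).
\]
The pairs for which $U(0)$ and $\partial_\xi h(0)$ are invertible form an algebraic group $G_n$, which is open in the affine space of all pairs. When $\Lambda$ is a field, the tangent space at $v$ to the orbit of $v$ is
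\[
\g v=\Big\{Vv+\sum_lb_l\,\partial_{\xi_l}v\ \Big|\ V\in\mathrm{Mat}_s(\Lambda_{[n]}),\ b_l\in(\eta,\xi)\Lambda_{[n]}\Big\}.
\]
At $\gamma\in G_n(\Lambda)$, the differential of the orbit map of $v$ has image $\gamma\cdot\g v=\g(\gamma\cdot v)$. So, if a $\K$-derivation $D$ of $\Lambda$ acts on $\Lambda_{[n]}^s$ coefficientwise, we have
\begin{equation}\label{eq:orbit}
D(\gamma\cdot v)\in\gamma\cdot(Dv+\g v).
\end{equation}

Fix a prime ideal $\p\subset P$ containing $(f)$, and set
\[
C=P/\p,\qquad L=\Frac(C),\qquad\q=\p\cap R,\qquad L_0=\Frac(R/\q).
\]
Expanding $g(\y+\eta,\x+\xi)$ and reducing its coefficients modulo $\p$ defines a ring homomorphism $\tau:P\lgw C_{[n]}\subset L_{[n]}$. We set $j=\tau(f)$.

\begin{definition}\label{def:jet}
Let $\gamma_\cb=(U,h)$ be the pair whose coefficients are indeterminates $\cb$, and let $F_\alpha\in C[\cb]$ be the coefficients of $F=\gamma_\cb\cdot j$. The \emph{jet morphism} of order $n$ along $\p$ is
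\[
\theta_{\p,n}:\W{\y,\w}\lgw C\{\!\{\cb\}\!\},\qquad\y\mapsto\y,\quad w_\alpha\mapsto F_\alpha.
\]
\end{definition}

The $F_\alpha$ are linear forms in the coefficients of $U$, so they vanish at $\cb=0$. The ring $C\{\!\{\cb\}\!\}$ is a domain, since its completion is $\wdh C\lb\cb\rb$. We look at a cone from its vertex, as in Osgood's example, so that analytic relations between the $F_\alpha$ are forced to be polynomial.

Let $\cD=\Der_{L_0}(L)$ be the space of all $L_0$-derivations of $L$. Let $\cA_0\subset\cD$ be the subspace of analytic derivations which kill $\y$. The generic rank of $R\lgw C$ is
\[
\rho=\dim(C)-\dim_L(\cA_0)\leq\dim(R/\q).
\]

\begin{lemma}\label{lem:ranks}
We have
\[
\Gr(\theta_{\p,n})=\rho+\dim_L(\g j+\cA_0j),\qquad\Wr(\theta_{\p,n})=\dim(R/\q)+\dim_L(\g j+\cD j).
\]
Hence these two ranks are equal if and only if the following conditions hold:
\[
\textup{(R1)}\quad\rho=\dim(R/\q),\qquad\qquad\textup{(R2)}\quad\cD j\subset\g j+\cA_0j.
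\]
Both conditions are invariant under contact equivalence.
\end{lemma}

\begin{proof}
The pair $\gamma_\cb$ belongs to $G_n(L(\cb))$. The partial derivatives of $F$ with respect to $\cb$ therefore span $\gamma_\cb\cdot(\g j\otimes L(\cb))$. If a derivation $D$ of $L$ is extended by $D\cb=0$, then $DF=\gamma_\cb\cdot Dj$. The analytic derivations of $C\{\!\{\cb\}\!\}$ are spanned by $\cA(C)$ and the $\partial_\cb$, and those which kill $\y$ are spanned by $\cA_0$ and the $\partial_\cb$. This gives the first formula.

In characteristic zero, $\trdeg_{L_0}L_0(F)$ is the dimension of the space of vectors $DF$, where $D\in\Der_{L_0}(L(\cb))$. On finitely many elements of $L$, such a derivation agrees with an $L(\cb)$-linear combination of elements of $\cD$. The same computation thus gives
\[
\trdeg_{L_0}L_0(F)=\dim_L(\g j+\cD j).
\]
Let $\mathfrak a$ be the kernel of $R[\w]\lgw C[\cb]$. Let $G\in\Ker(\theta_{\p,n})$ and write $G=\sum_dG_d$, where $G_d\in R[\w]$ is homogeneous of degree $d$ in $\w$. The image of $G_d$ is homogeneous of degree $d$ in the coefficients of $U$, so every $G_d$ belongs to $\mathfrak a$. By Krull's intersection Theorem, $\mathfrak a$ generates $\Ker(\theta_{\p,n})$. Therefore $\Wr(\theta_{\p,n})$ is the dimension of $(R[\w]/\mathfrak a)_{(\y,\w)}$. By the dimension formula \cite[Theorem 15.6]{Mat2}, this is $\dim(R/\q)+\trdeg_{L_0}L_0(F)$.

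Finally, let $f'=U\psi(f)$ and $\p'=\psi(\p)$. We identify $P/\p'$ with $C$ by means of $\psi$, which preserves $\q$, $\cD$ and $\cA_0$. By Taylor's formula, the jet of $f'$ is
\begin{equation}\label{eq:jetchange}
j'=\gamma_0\cdot j,
\end{equation}
where $\gamma_0\in G_n(C)$ is given by $U(\y+\eta,\x+\xi)$ and $\psi(\y+\eta,\x+\xi)-\psi(\y,\x)$. The invariance of (R2) follows from \eqref{eq:orbit}.
\end{proof}

\begin{remark}\label{rk:finite}
If $C$ is finite over $R$, then $\cD=0$ and $\dim(C)=\dim(R/\q)$. So (R1) and (R2) hold for every $n$.
\end{remark}

\section{Proof of the algebraization Theorem}\label{sec:proof}

\subsection{Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:equiv}}

The \emph{Kodaira--Spencer class} $\kappa(f)$ is the image of $df\in\Omega^s$ in $T(f)\otimes_P\Omega$. It vanishes if and only if
\[
E(f)\in J(f)M
\]
for every $P$-module $M$ and every $R$-derivation $E:P\lgw M$. Here $J(f)M$ denotes the image of $J(f)\otimes M$ in $M^s$. The following result is the precise form of Theorem \ref{thm:criterion}.

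\begin{theorem}\label{thm:equiv}
Consider any Weierstrass family of characteristic zero, and let $f\in P^s$ be a presentation of $B$. The following conditions are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $R\lgw B$ is algebraizable;
\item $\kappa(f)=0$;
\item $f$ is contact equivalent to an element of $R\langle\x\rangle^s$;
\item $\Gr(\theta_{\p,n})=\Wr(\theta_{\p,n})$ for all $\p\in\Ass T(f)$ and all $n\geq1$;
\item $\Gr(\theta_{\p,n})=\Wr(\theta_{\p,n})$ for all $\p\in\Ass T(f)$ and one admissible $n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:equiv}]
Let $f$ be a presentation of $B$. It is also a presentation of $\wdh B$, with Tjurina module $T(f)\otimes\wdh P$. Let $\p\in\Ass T(f)$ and $n\geq1$. The ideal $\p\wdh P$ is prime by Proposition \ref{prop:W}\,\ref{W:artin}, and it is associated to $T(f)\otimes\wdh P$ by flatness. The jet morphism along $\p\wdh P$ is the completion of $\theta_{\p,n}$.

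Since $\wdh\phi$ is algebraizable, the implication (a)$\Rightarrow$(d) for the family of formal power series gives $\Gr(\theta_{\p,n})=\Fr(\theta_{\p,n})$. By Lemma \ref{lem:rank}, $\Gr(\theta_{\p,n})=\Wr(\theta_{\p,n})$. The implication (d)$\Rightarrow$(a) for the given family shows that $\phi$ is algebraizable.
\end{proof}

It remains to prove Theorem \ref{thm:equiv}. The implication (d)$\Rightarrow$(e) is clear. We prove (c)$\Rightarrow$(a)$\Rightarrow$(b) in $\S\S$\ref{ssec:ab}, (b)$\Rightarrow$(c) in $\S\S$\ref{ssec:bc}, (c)$\Rightarrow$(d) in $\S\S$\ref{ssec:cd} and (e)$\Rightarrow$(b) in $\S\S$\ref{ssec:eb}.

\subsection{Polynomial presentations}\label{ssec:ab}

Suppose that $B$ has a presentation $g\in R\langle\x\rangle^s$. By Lemma \ref{lem:etale}, we have $g=(t_1,\ldots,t_s)$ on the solution of an \'etale system $E$. Then $B\simeq\W{\y,\x,\tb}/(E,t_1,\ldots,t_s)$, which proves (c)$\Rightarrow$(a).

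Now suppose that $B$ has a polynomial presentation. After increasing the sizes, we obtain presentations $f^+=(f,\x',0)$ and $g^+\in R[\x,\x']^{s^+}$ of the same size. By Lemma \ref{lem:contact}, $f^+=Ug^+(\psi)$. Let $E$ be any $R$-derivation of $\W{\y,\x,\x'}$ with values in a module $M$. Since $g^+$ is a polynomial over $R$, the Leibniz rule and \eqref{eq:J} give
\[
E(f^+)=E(U)\,g^+(\psi)+U\sum_l(\partial_lg^+)(\psi)\,E(\psi_l)\in J(f^+)M.
\]
We apply this to the composite of the substitution $\x'=0$ with $d:P\lgw\Omega$, and keep the first $s$ components. We get $df\in J(f)\Omega$, which proves (a)$\Rightarrow$(b).

\subsection{N\'eron desingularization and a trivial deformation}\label{ssec:bc}

We assume that $\kappa(f)=0$ and prove (c). Popescu's Theorem gives a deformation of $f$ to an algebraic vector, and the hypothesis makes it trivial to first order at $f$. The difficulty is to obtain triviality along the whole deformation. We do so by fixing the number of generators of $J(f)$ in advance.

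\medskip\noindent
(1) \emph{A first smooth algebra.} Write $P$ as a filtered colimit of smooth $R$-algebras. K\"ahler differentials and tensor products commute with filtered colimits. So there are a term $\sigma:S\lgw P$ of the system and a vector $\wdt f\in S^s$ with $\sigma(\wdt f)=f$, such that $d\wdt f$ vanishes in $T(f)\otimes_S\Omega_{S/R}$.

Let $u_1,\ldots,u_e$ generate $S$ over $R$. As $\Omega_{S/R}$ is projective, there are $\delta_i\in\Der_R(S)$ such that $du=\sum_i\delta_i(u)\,du_i$ for all $u\in S$. Thus, for every $R$-derivation $E$ from $S$ to an $S$-module,
\begin{equation}\label{eq:chain}
E(\wdt f)=\sum_i\delta_i(\wdt f)\,E(u_i).
\end{equation}
Let $v_1,v_2,\ldots\in S^s$ be the list of the vectors $\wdt f_ie_j$ and $\delta_i(\wdt f)$. The choice of $S$ implies that $\sigma(\delta_i\wdt f)\in J(f)$. Together with \eqref{eq:chain} for $E=\partial_{x_l}\circ\sigma$, this shows that the $\sigma(v_\nu)$ generate $J(f)$. We renumber them so that $\sigma(v_1),\ldots,\sigma(v_\mu)$ is a minimal system of generators.

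\medskip\noindent
(2) \emph{A second smooth algebra.} Choose a later term $S'$ of the system in which every $v_\nu$ becomes an $S'$-linear combination of $v_1,\ldots,v_\mu$. We keep the notation $\sigma$ for $S'\lgw P$, and we use the same symbols for elements of $S$ and for their images in $S'$.

The ideal $\mathfrak n=\sigma^{-1}(\m)$ has residue field $\K$. By smoothness, there is a tuple $\z$ of elements of $\mathfrak n$ such that $R[\z]\lgw S'$ is \'etale at $\mathfrak n$. The Henselization of $S'_{\mathfrak n}$ is then $R\langle\z\rangle$. We regard every $u\in S'$ as a series $u(\y,\z)\in R\langle\z\rangle$, so that $\sigma(u)=u(\y,\zeta)$ where $\zeta=\sigma(\z)$.

Let $\ell(\y,\x)$ be the linear part of $\zeta$. Set $Q=\K[t]\lb\y,\x\rb$ and consider the $R$-algebra homomorphism
\[
\Sigma:S'\lgw Q,\qquad\Sigma(u)=u\big(\y,\zeta+t(\ell-\zeta)\big).
\]
It satisfies $\Sigma(u)\equiv\sigma(u)$ modulo $\m^2Q$. The vector $f_t=\Sigma(\wdt f)$ equals $f$ at $t=0$, and its value $g$ at $t=1$ belongs to $R\langle\x\rangle^s$.

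\medskip\noindent
(3) \emph{Infinitesimal triviality.} Let $\mathcal M\subset Q^s$ be generated by $\Sigma(v_1),\ldots,\Sigma(v_\mu)$. It contains every $\Sigma(v_\nu)$. Let $\mathcal J\subset Q^s$ be generated by the vectors $f_{t,i}e_j$ and $\partial_{x_l}f_t$. By \eqref{eq:chain},
\[
\partial_tf_t=\sum_i\partial_t(\Sigma u_i)\,\Sigma(\delta_i\wdt f),\qquad
\partial_{x_l}f_t=\sum_i\partial_{x_l}(\Sigma u_i)\,\Sigma(\delta_i\wdt f).
\]
The first equality shows that $\partial_tf_t\in\m^2\mathcal M$. The second one, together with the relations chosen in (2), expresses the generators of $\mathcal J$ in terms of $\Sigma(v_1),\ldots,\Sigma(v_\mu)$ through a matrix $H(t)$. Its entries are polynomials in elements of the form $\Sigma(u)$ and $\partial_{x_l}\Sigma(u)$. Hence $H(t)\equiv H(0)$ modulo $\m Q$.

Now $H(0)$ expresses a system of generators of $J(f)$ in terms of a minimal one, so it has rank $\mu$ modulo $\m$. Some $\mu\times\mu$ minor of $H(t)$ is therefore a unit of $Q$, and $\mathcal J=\mathcal M$. We obtain
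\[
\partial_tf_t=V_tf_t+\sum_lb_{t,l}\,\partial_{x_l}f_t,
\]
where the matrix $V_t$ and the vector $b_t$ have entries in $\m^2Q$.

\medskip\noindent
(4) \emph{Integration.} Consider the differential equations
\[
\partial_t\Psi_t=-b_t(\y,\Psi_t),\quad\Psi_0=\x,\qquad\qquad\partial_tU_t=V_t(\y,\Psi_t)\,U_t,\quad U_0=\mathrm{Id}.
\]
The characteristic is zero and the coefficients lie in $\m^2Q$, so Picard iteration converges $\m$-adically. It gives unique solutions with entries in $Q$, and $\Psi_t\equiv\x$, $U_t\equiv\mathrm{Id}$ modulo $\m^2Q$. The vectors $f_t(\y,\Psi_t)$ and $U_tf$ solve the same linear equation with the same initial value, so they are equal. At $t=1$ we get
\[
g(\y,\Psi_1)=U_1f.
\]
This is a system of equations with coefficients in the family, and its unknowns $\Psi_1$ and $U_1$ are free to depend on all the variables. By Proposition \ref{prop:W}\,\ref{W:artin}, it has a solution in $P$ which is congruent to $(\x,\mathrm{Id})$ modulo $\m^2$. Hence $f$ is contact equivalent to $g$.

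\subsection{Jet morphisms of algebraic presentations}\label{ssec:cd}

We prove (c)$\Rightarrow$(d). By \eqref{eq:J} and Lemma \ref{lem:ranks}, we may assume that $f\in R\langle\x\rangle^s$. Let $\p\in\Ass T(f)$. We check (R1) and (R2), with the notation of $\S\S$\ref{ssec:jets}.

The module $T(f)$ is extended from $R\langle\x\rangle$, and $T(f)_\p$ has depth zero. By \cite[Theorem 23.3]{Mat2}, the fibre of the flat homomorphism $R\langle\x\rangle\lgw P$ has depth zero at $\p$. This fibre is Cohen--Macaulay because $P$ is, so it has dimension zero at $\p$. Therefore $\p$, $\p\cap R\langle\x\rangle$ and $\p_1=\p\cap R[\x]$ have the same height. Let $L_1=L_0(\x)\subset L$ and $e=\trdeg_{L_0}L_1$. By the dimension formula,
\[
\dim(C)=\dim\,(R[\x]/\p_1)_{(\y,\x)}=\dim(R/\q)+e.
\]
An element of $\cA_0$ is determined by its values on $\x$, so the restriction map $\cA_0\lgw\Der_{L_0}(L_1,L)$ is injective. Its target has dimension $e$. Hence
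\[
\rho=\dim(C)-\dim_L(\cA_0)\geq\dim(R/\q).
\]
The opposite inequality always holds. This proves (R1), and shows that the restriction map is bijective.

Every $D\in\cD$ thus agrees on $L_1$ with some $\delta\in\cA_0$. The coefficients of $j$ are residues of elements of $R\langle\x\rangle$, so they are algebraic over $L_1$. Hence $Dj=\delta j$, which proves (R2).

\subsection{From ranks to the Kodaira--Spencer class}\label{ssec:eb}

We prove (e)$\Rightarrow$(b). The role of (R1) is explained by the following Lemma.

\begin{lemma}\label{lem:span}
If \textup{(R1)} holds, the space $\Der_R(P,L)$ is spanned by $\cD$ and the $\partial_{x_l}$.
\end{lemma}

\begin{proof}
Set $V=(\p/\p^2)\otimes L$, and let $V_0$ be the kernel of the partial gradient $\partial_\x:V\lgw L^N$. The image of this map is the orthogonal of $\cA_0\subset L^N$. Therefore
\[
\dim(V_0)=\het(\p)-N+\dim(\cA_0)=m-\rho.
\]
The elements of $\q$ span a subspace of $V_0$. By Proposition \ref{prop:W}\,\ref{W:jac} applied to $\q\subset R$, its dimension is at least $m-\dim(R/\q)$. By (R1), $V_0$ is spanned by $\q$.

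Let $E\in\Der_R(P,L)$. It induces a linear form on $V$ which kills $\q$, hence $V_0$. So there are $b_l\in L$ such that $E-\sum b_l\partial_{x_l}$ kills $\p$. This difference induces an element of $\cD$.
\end{proof}

Let $n$ be admissible and assume (R1) and (R2) for every $\p\in\Ass T(f)$. Since $\Omega$ is flat, the map \eqref{eq:adm} remains injective after tensoring with $\Omega$. So we may fix $\p$, and it suffices to prove that $\kappa(f)$ vanishes after tensoring with $\Lambda=P_\p/\p^{n+1}P_\p$.

We regard $L_{[n]}$ as a $P$-algebra through $\tau$, and we claim that $\Lambda$ is a quotient of it. Indeed, $\tau$ induces a local homomorphism $\Lambda\lgw L_{[n]}$. It is bijective on residue fields, and injective on cotangent spaces by Proposition \ref{prop:W}\,\ref{W:jac}. Choose linear forms $\lambda_1,\ldots,\lambda_d$ in $(\eta,\xi)$ which form a basis of a complement to the image of the cotangent space. Then $\Lambda\lgw L_{[n]}/(\lambda_1,\ldots,\lambda_d)$ is surjective. Both rings have length $\binom{n+\het(\p)}{n}$, so it is bijective. This proves the claim. It is therefore enough to show that $\kappa(f)$ vanishes after tensoring with $L_{[n]}$.

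Let $\mathcal E$ be the set of the derivations $P\lgw L_{[n]}$ of the form $\tau\circ\partial_{x_l}$ or $D\circ\tau$, where $D\in\cD$ acts on coefficients. They are $R$-derivations, because $\tau(R)\subset(L_0)_{[n]}$. We have
\begin{equation}\label{eq:E}
E(f)\in J(f)L_{[n]}\qquad\text{for every }E\in\mathcal E.
\end{equation}
This is clear for $\tau\circ\partial_{x_l}$. For $D\circ\tau$, condition (R2) gives $Dj\in\g j+\cA_0j$. The space $\g j$ lies in $J(f)L_{[n]}$, because $b\,\partial_{\xi_l}j=b\,\tau(\partial_{x_l}f)$ whenever $b\in(\eta,\xi)$. The space $\cA_0j$ lies there too, because $\delta=\sum b_l\partial_{x_l}\in\cA_0$ satisfies $\delta j=\sum b_l\,\tau(\partial_{x_l}f)$.

The module $\Omega\otimes_PL_{[n]}$ is flat over an Artinian local ring, so it is free. Let $\Omega'$ be a free direct summand of finite rank containing all the $df_i$. The elements of $\mathcal E$ define linear forms on $\Omega'$. By Lemma \ref{lem:span} and Nakayama's Lemma, these forms generate the dual of $\Omega'$. It follows from \eqref{eq:E} that the coordinates of $df$ in a basis of $\Omega'$ belong to $J(f)L_{[n]}$. This is the required vanishing, and the proof of Theorem \ref{thm:equiv} is complete.

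\section{Applications}\label{sec:appl}

\subsection{Nested approximation}

Once a morphism is known to be algebraizable, we can use the following variant of the nested approximation Theorem for algebraic power series. The argument is the usual one, cf. \cite{Ro,Sh}.

\begin{lemma}\label{lem:nested}
Let $G\in\W{\y,\ub}[\x,\vb]^p$. Let $\wdh\ub(\y)$ and $\wdh\vb(\y,\x)$ be formal power series with $\wdh\ub(0)=0$ and $G(\y,\wdh\ub,\x,\wdh\vb)=0$. For every $k\in\N$, there is a solution, with $\ub$ in $R$ and $\vb$ in $P$, which is congruent to $(\wdh\ub,\wdh\vb)$ modulo $\m^k\wdh P$.
\end{lemma}

\begin{proof}
We may assume that $k\geq2$ and, after a translation, that $\wdh\vb(0)=0$. The system $G(\y,\wdh\ub,\x,\vb)=0$ is polynomial in $\vb$ over $\wdh R[\x]$. By Theorem \ref{thm:popescu}, we may assume that $\wdh\vb$ has entries in $\wdh R\langle\x\rangle$. By Lemma \ref{lem:etale}, it is part of the solution $\wdh\tb$ of an \'etale system $E\in\wdh R[\x,\tb]^e$, where $\tb=(\vb,\tb')$.

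The local ring of $\wdh R[\x,\tb]/(E)$ at the origin embeds in its completion $\wdh P$. So there is an identity
\[
H_0(\x,\tb)\,G(\y,\wdh\ub,\x,\vb)=H(\x,\tb)\,E(\x,\tb)
\]
between polynomials over $\wdh R$, with $H_0(0)\neq0$. Comparing the coefficients of the monomials in $(\x,\tb)$ gives a finite system of equations in the variables $\y$ alone. Its unknowns are $\ub$ and the coefficients of $H_0$, $H$ and $E$. By Proposition \ref{prop:W}\,\ref{W:artin}, it has a solution in $R$ which is congruent to the given one modulo $(\y)^k$. The new system $E$ is still \'etale, and its solution in $P$ is congruent to $\wdh\tb$ modulo $\m^k\wdh P$. Its first components give $\vb$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:LR}}

Since $\wdh\phi$ is isomorphic to $\wdh{\phi'}$, it is algebraizable. By Theorem \ref{thm:main}, so is $\phi$. We can therefore write
\[
A=R/(p),\quad B=P/(f),\quad A'=\W{\ub}/(p'),\quad B'=\W{\ub,\vb}/(f'),
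\]
where $f$ is polynomial in $\x$ and $f'$ is polynomial in $\vb$. Choose lifts $\wdh\ub(\y)$ of $a(\ub)$ and $\wdh\vb(\y,\x)$ of $b(\vb)$. There are matrices $\wdh M(\y)$ and $\wdh M'(\y,\x)$ such that
\[
p'(\wdh\ub)=\wdh M\,p,\qquad f'(\wdh\ub,\wdh\vb)=\wdh M'f.
\]
Lemma \ref{lem:nested} applies to this system, with $M-\wdh M(0)$ among the unknowns depending on $\y$ only. It provides morphisms $\alpha$ and $\beta$, as close to $a$ and $b$ as we wish, such that $\beta\circ\phi'=\phi\circ\alpha$.

We may assume that $\alpha$ and $a$ have the same linear part. Then $\alpha$ is surjective on cotangent spaces, hence surjective. Moreover $a^{-1}\circ\wdh\alpha$ is a surjective endomorphism of a Noetherian ring, so $\alpha$ is injective. The same argument applies to $\beta$.

Finally, a Nash germ $\Phi'$ has the presentation $\y-\Phi'(\x)\in R\langle\x\rangle^m$, so it is algebraizable by Theorem \ref{thm:equiv}. A $C^\infty$ equivalence gives a formal one by taking Taylor series. \qed

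\subsection{Proof of Corollary \ref{cor:elim}}

i) We may assume that $A=R$. By Theorem \ref{thm:main}, $B=P/(f)$ with $f\in R[\x]^s$. An element $\wdh u\in\Ker(\wdh\phi)$ satisfies an equation $\wdh u=\sum\wdh v_if_i$. By Lemma \ref{lem:nested}, it is a limit of elements of $\Ker(\phi)$. So it belongs to the closed ideal $\Ker(\phi)\wdh R$.

Now let $h=\wdh\phi(\wdh u)\in B$, where we may assume that $\wdh u(0)=0$. Extend $\phi$ to $\phi_1:\W{\y,w}\lgw B$ by $w\mapsto h$. Its completion has the polynomial presentation $(f,w-\wdh u)$. By the first part, $w-\wdh u$ is a limit of elements of $\Ker(\phi_1)$. So some $G\in\Ker(\phi_1)$ satisfies $\partial_wG(0)\neq0$. Up to a unit we have $G=w-u$ with $u\in R$, and then $h=\phi(u)$.

\smallskip
ii) We may assume that $B=P/I$ is nonzero. The last equality follows from i), applied to $R\lgw B$. For the first assertion we need an algebraic model in which the given coordinates $\x$ are algebraic. We obtain it by writing them as quotients of functions on the base. Let $\w=(w_1,\ldots,w_N)$, $R_1=\W{\y,w_0,\w}$ and
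\[
B_1=\W{\y,w_0,\w,\x}/(I,\ \w-w_0\x)\simeq B\{\!\{w_0\}\!\}.
\]
The completion of $B_1$ has a presentation with entries in $\wdh R_1\langle\x\rangle$. By Theorems \ref{thm:equiv} and \ref{thm:main}, $B_1\simeq R_1\{\!\{\z\}\!\}/(g)$ with $g$ polynomial in $\z$. Set $H_1=R_1\langle\z\rangle/(g)$. It is a subring of $B_1$ with the same completion, so $B_1$ is faithfully flat over it. Since $w_l\in w_0B_1$, we get $w_l\in w_0H_1$. As $w_0$ is not a zero divisor in $B_1$, this means that $x_l\in H_1$.

The elements $w_l$ vanish in $H=H_1/(w_0)$, so $H$ is a quotient of $R\langle\z\rangle$. Its completion is $\wdh B$. The homomorphism $R\langle\x\rangle\lgw H$ is surjective on cotangent spaces, so it is surjective by the implicit function Theorem for Henselian rings. Its kernel $I_0$ satisfies $I_0\wdh P=I\wdh P$. By faithful flatness, $I_0P=I$. \qed

\subsection{Holomorphic maps and proof of Theorem \ref{thm:global}}

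We now work with convergent power series over $\C$. A holomorphic map between manifolds is \emph{regular} at a point if the morphism of local rings at this point satisfies $\Gr=\Wr$.

\begin{theorem}[{Paw\l ucki \cite{Pa}, see also \cite[Theorem 1.1]{BCR3}}]\label{thm:paw}
The non-regular points of a holomorphic map between complex manifolds form a closed analytic set.
\end{theorem}

Theorem \ref{thm:global} is local on $Y$, and algebraizability is not affected by a closed embedding of $Y$. So we may assume that $Y$ is open in $\C^m$. A \emph{chart} is an open subset of $X$ realized as the subspace $\{f=0\}$ of an open subset of $Y\times\C^N$, in such a way that $\Phi$ is the projection. At every point $b$ of a chart, the germ of $f$ is a presentation of $\cO_{X,b}$. Its Tjurina module is the stalk $\cT_b$ of a coherent sheaf $\cT$.

\begin{lemma}\label{lem:uniform}
Let $a$ be a point of a chart, and let $S_1,\ldots,S_r$ represent the irreducible germs defined by the associated primes of $\cT_a$. There is an integer $n$ which is admissible at every point $b$ close to $a$. At such a point, the associated primes of $\cT_b$ are the ideals of the branches of the $S_i$ at $b$.
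\end{lemma}

\begin{proof}
At $a$ we have embeddings $\cO_{S_i}\subset\cT$. A primary decomposition gives an embedding $\cT\subset\bigoplus\cT_i$, where $\cT_i$ is a quotient of $\cT$ whose only associated prime is the ideal $\mathcal I_i$ of $S_i$. We choose $n$ such that $\mathcal I_i^{n+1}\cT_i=0$ for all $i$. The annihilators of the powers of $\mathcal I_i$ form a finite filtration of $\cT_i$. Its successive quotients are torsion-free over $\cO_{S_i}$, so they embed in free $\cO_{S_i}$-modules.

By coherence, these embeddings and identities persist at nearby points $b$. This gives the description of $\Ass\cT_b$. Moreover $\cT_{i,b}$ embeds in the sum of its localizations at the minimal primes $\p$ of the radical ideal $\mathcal I_{i,b}$. Each of these localizations is killed by $\p^{n+1}$. Hence $n$ is admissible at $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}\,\textup{i)}]
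We work near $a$, with the notation of Lemma \ref{lem:uniform}. Let $j(b)\in\C_{[n]}^s$ be the $n$-jet of $f$ at $b$. Let $\pi_i:\wdt S_i\lgw S_i$ be a resolution of singularities, and consider the holomorphic map between manifolds
\begin{equation}\label{eq:Theta}
\Theta_i(\wdt b,\cb)=\big(\Phi(\pi_i(\wdt b)),\ \gamma_\cb\cdot j(\pi_i(\wdt b))\big).
\end{equation}
The germ of $\wdt S_i$ at $\wdt b$ dominates one branch of $S_i$ at $b=\pi_i(\wdt b)$, and every branch arises in this way. Let $\p$ be the ideal of this branch. The morphism of local rings defined by $\Theta_i$ at $(\wdt b,0)$ has the same kernel and the same generic rank as $\theta_{\p,n}$. By Theorem \ref{thm:equiv}, we have near $a$
\[
\mathcal N=\bigcup_i\pi_i(Z_i),\qquad Z_i=\{\wdt b\in\wdt S_i\mid\Theta_i\text{ is not regular at }(\wdt b,0)\}.
\]
This set is analytic, by Theorem \ref{thm:paw} and Remmert's proper mapping Theorem.

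Suppose that $a\in\mathcal N$. The germs $(S_i,a)$ are irreducible, so $\pi_i^{-1}(a)\subset Z_i$ for some $i$. By Remark \ref{rk:finite}, $a$ is not isolated in $S_i\cap\Phi^{-1}(\Phi(a))$. Set $\Delta=(\Phi\circ\pi_i)^{-1}(\Phi(a))$. Since $\pi_i$ is proper, there is a sequence $\wdt b_\nu$ in $\Delta\smallsetminus\pi_i^{-1}(a)$ which converges to a point $\wdt a\in\pi_i^{-1}(a)$.

The map $\Theta_i$ is constant on $\Delta\times\{0\}$. By the identity principle, it has the same kernel at all points of a connected component of this set. As $\Delta$ is locally connected, $\wdt b_\nu\in Z_i$ for large $\nu$. Hence $a$ is not isolated in $\mathcal N\cap\Phi^{-1}(\Phi(a))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}\,\textup{ii)}]
Let $a\in X$. After shrinking $Y$ around $\Phi(a)$, we can cover $X$ by finitely many charts, and we may assume that they have the same size. By Lemma \ref{lem:contact} and \eqref{eq:J}, the subgerms of $(X,b)$ defined by $\Ass\cT_b$ do not depend on the chart. By Lemma \ref{lem:uniform}, those of a given dimension $d$ are the branches of a closed analytic subset $X_d\subset X$.

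Fix $\p\in\Ass\cT_a$, of dimension $d$, and $n\geq1$. Let $\pi:\wdt S\lgw X_d$ be the connected component of a resolution of $X_d$ which dominates the branch defined by $\p$. The map $\Phi\circ\pi$ is proper. For $\wdt b\in\wdt S$, the orbit
\[
O(\wdt b)=G_n(\C)\cdot j(\pi(\wdt b))\subset\C_{[n]}^s
\]
does not depend on the chart, by Lemma \ref{lem:contact} and by \eqref{eq:jetchange} applied to the maximal ideal. Let $\PP$ and $\PP'$ be the projective completions of $\C_{[n]}^s$ and of the space of the $\cb$. Let $Z\subset\wdt S\times\PP$ be the closure of the union of the sets $\{\wdt b\}\times O(\wdt b)$.

Let $\mathcal U\subset\wdt S$ be a connected open set lying over one chart. The map $(\wdt b,\cb)\mapsto\gamma_\cb\cdot j(\pi(\wdt b))$ is polynomial in $\cb$. So the closure of its graph in $\mathcal U\times\PP'\times\PP$ is an irreducible analytic set. It projects properly onto $Z\cap(\mathcal U\times\PP)$, because $G_n$ is dense in $\PP'$. By Remmert's Theorem, $Z\cap(\mathcal U\times\PP)$ is analytic and irreducible. Since $\wdt S$ is connected, the same is true of $Z$.

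The map $(\Phi\circ\pi)\times\mathrm{Id}:Z\lgw Y\times\PP$ is proper. Its image $Z'$ is therefore an analytic set, whose dimension is the generic rank of this map. Near a point over $a$, the map $\Theta$ given by \eqref{eq:Theta} is the composite of this map with a generically submersive map to $Z$. So $\Theta$ has generic rank $\dim(Z')$ and takes its values in $Z'$. Hence $\Wr(\theta_{\p,n})\leq\dim(Z')=\Gr(\theta_{\p,n})$, and we conclude by Theorem \ref{thm:equiv}.
\end{proof}

\section{On non-algebraizable morphisms}\label{sec:examples}

We end with examples showing the role of each condition. The base field is $\R$ or $\C$. A germ $\Phi:(\K^N,0)\lgw(\K^m,0)$ has the presentation $f=\y-\Phi(\x)$, and $T(f)$ is the cokernel of the Jacobian matrix of $\Phi$. If the generic rank of $\Phi$ is smaller than $m$, then $(f)\in\Ass T(f)$, and (R1) at this prime says that $\Phi$ is regular. So algebraizable germs are regular, and Osgood's germ $(u,uv,uve^v)$ is not algebraizable. Over $\R$ it is the germ of an analytic map defined on a sphere, so Theorem \ref{thm:global}\,ii) has no real analogue.

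Regularity is not sufficient. The germ
\[
\Phi(u,v,w)=(u,\ uv,\ uve^v+w^2)
\]
has Jacobian determinant $2uw$, so it is regular. The plane $w=0$ is a component of the support of $T(f)$, and $\Phi$ restricts to Osgood's germ on it. Hence (R1) fails and $\Phi$ is not algebraizable. Condition (R2) is needed as well. Whitney's surface \cite{Wh}
\[
uv(v-u)\big(v-(3+w)u\big)(v-4e^wu)=0
\]
is not algebraizable over a point, although (R1) is void in this case.

Finally, Gabrielov \cite{Ga1} constructed formal series $\wdh a(y_1)$ and $\wdh b(y_1,y_2)$ such that
\[
h(u,v)=\wdh a(u)\,uve^v+\wdh b(u,uv)
\]
converges and vanishes at the origin, while $u$, $uv$, $uve^v$ and $h$ satisfy no convergent relation, see \cite[\S1.3]{BCR1}. The germs $(u,uv,uve^v,h)$ and $(u,uv,uve^v,0)$ are thus formally equivalent but not analytically equivalent, as observed by Shiota \cite{Sh}. So the hypothesis on $\phi'$ cannot be removed from Corollary \ref{cor:LR}.

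The same series shows why nilpotent elements require more than the usual ranks. Consider
\[
\phi:\K\{y_1,\ldots,y_5\}\lgw\K\{u,v,\varepsilon\}/(\varepsilon^2),\qquad\phi(\y)=(u,\ uv,\ \varepsilon,\ \varepsilon uve^v,\ \varepsilon h).
\]
After reduction modulo $\varepsilon$, the three ranks of $\phi$ are equal to $2$. Yet $\Ker(\phi)=(y_3,y_4,y_5)^2$ by Gabrielov's result, whereas $\Ker(\wdh\phi)$ contains $y_5-\wdh a\,y_4-\wdh b\,y_3$. By Corollary \ref{cor:elim} and Theorem \ref{thm:criterion}, this defect is detected by one of the jet morphisms of $\phi$.

\end{document}
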